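\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ran}{range}
\DeclareMathOperator{\re}{Re}

\title{Learning matrix product states from single-qubit measurements via adaptive sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a sketching algorithm that learns a matrix product state by measuring one qubit at a time, with no entangling gates. It learns every $n$-qubit state of bond dimension $D$ to infidelity $\eps$ in time $n^{\poly(D)\log n}\poly(1/\eps)$, without any injectivity or conditioning assumption. To our knowledge, no subexponential-time algorithm was known in this model, even for constant $D$. If the nonzero Schmidt coefficients are at least inverse polynomial, the time is polynomial in $n$ for every fixed $D$. The algorithm chooses each measurement using earlier outcomes on the same copy. We prove that without this feed-forward, exponentially many copies are needed already for $D=4$.
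\end{abstract}

\maketitle

\section{Introduction}

A matrix product state (MPS) is a quantum state whose amplitudes form a low-rank tensor train (TT) \cite{Ose}. Such a state has few parameters, and it has been known since 2010 that it can be learned in polynomial time by an experimenter who can run a disentangling circuit on it \cite{Cra,LLP}. Experiments such as \cite{Lan} instead measure the qubits individually. In that setting the known guarantees need further hypotheses, typically that the state is stably determined by its marginals on short windows. This leaves a basic question open: can \emph{every} MPS be learned from single-qubit measurements without exponential cost?

Formally, we receive copies of an unknown unit vector $\psi\in(\bC^2)^{\otimes n}$ of TT rank at most $D$. We may measure the qubits of a copy one at a time, choosing the next qubit and its basis from all outcomes seen so far. We must output the cores of a unit vector $\hat\psi$ of TT rank at most $D$ whose infidelity $1-|\hat\psi^*\psi|^2$ is at most $\eps$.

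Our method resembles the density estimator of Hur, Hoskins, Lindsey, Stoudenmire and Khoo \cite{HHLSK}. Their idea is to replace the exponentially large equation for each core by a small sketched one. The sketch functions are built recursively and are chosen to have low variance under sampling. In tomography, a sketch must also be measurable one qubit at a time. Our algorithm, Tensor Train via Adaptive Sketching (TT-AS), gives the following results.
\begin{itemize}
\item Every MPS can be learned in time $n^{\poly(D)\log n}\poly(1/\eps)$ (Theorem~\ref{thm:main}(a)).
\item If the nonzero squared Schmidt coefficients at all cuts are at least $\mu$, the time is $n^{\poly(D)}\poly(1/\eps,1/\mu)$ (Theorem~\ref{thm:main}(b)). Nothing is assumed about what short windows reveal.
\item Any two $n$-qubit mixed states of rank at most $r$ can be distinguished by single-qubit measurements with bias at least $n^{-\poly(r)}$ times their trace distance (Theorem~\ref{thm:detect}). This result supplies our sketches.
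\item If the bases for each copy are fixed before that copy is measured, then $2^{\Omega(n)}$ copies are needed, even for $D=4$ and $\mu=1/12$ (Theorem~\ref{thm:lower}).
\end{itemize}
The answer to the question above is therefore yes. We do not obtain polynomial time for all MPS: without a bound on $\mu$, our running time is quasi-polynomial. The polynomials in $D$ also have high degree, and we make no claim of practicality.

\subsection{Prior work}
Earlier results differ from ours in the measurements they allow or in the states they cover.
\begin{itemize}
\item \textbf{In relation to algorithms with entangling gates}: The sequential method of \cite{Cra,LLP} learns every MPS. It has been extended to logarithmic depth \cite{LCH}, to agnostic learning \cite{Bak,CC}, and to tree networks of unknown topology \cite{Coh}. Our outer loop, which learns nested supports along a chain or a balanced tree, is that of \cite{Cra,LLP,LCH}. Those algorithms use gates to project onto the supports already found. Our task is to do without these projections.

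\item \textbf{In relation to algorithms with local measurements}: The second scheme of \cite{Cra} and the methods of \cite{Bau,Fan} reconstruct a state from short-window marginals, under injectivity or invertibility conditions. Sketch tomography \cite{Tang} already combines TT sketching with classical shadows, and \cite{Kuz} fits a tensor network to randomized single-qubit data. By Theorem~\ref{thm:lower}, no method that fixes its single-qubit bases in advance can handle all MPS with subexponentially many copies.

\item \textbf{In relation to discrimination and certification}: Walgate, Short, Hardy and Vedral \cite{Wal} distinguish any two known orthogonal pure states by adaptive local measurements. Gupta, He and O'Donnell \cite{GHO}, following \cite{HPS}, certify any known pure state in this way. They also show that feed-forward is necessary for general states. A learner has no target state in hand and must work with mixed marginals. For mixed states, the general bound of Lancien and Winter \cite{LW} loses a factor exponential in $n$. We make this loss polynomial at fixed rank, by combining the argument of \cite{Wal} with a conditioning argument of the kind used in quantum Darwinism \cite{BPH,QR}.
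\end{itemize}

\subsection{Organization}
Section~\ref{sec:idea} identifies the equation that a sketch should satisfy, and Section~\ref{sec:alg} states the algorithm. Section~\ref{sec:exist} proves that suitable sketches exist and can be computed. The learning guarantees follow in Section~\ref{sec:mps} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:concl} lists what remains open. A compression subroutine is analyzed in Appendix~\ref{app:compress}.

\subsection{Notations}
We write $\|\cdot\|_1$, $\|\cdot\|$ and $\|\cdot\|_{\op}$ for the trace, Frobenius (or Euclidean) and spectral norms. An isometry is a matrix with orthonormal columns. Running time counts measurements and exact arithmetic operations, and diagonalizing a matrix costs a polynomial in its size.

\begin{defn}
A matrix $U$ with rows indexed by $x\in\{0,1\}^m$ is a \emph{TT of rank at most $N$} if
\[
U(x,\cdot)=C_1(x_1)\cdots C_m(x_m)\,C_{m+1},
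\]
where $C_1(x_1)$ is a row vector and all inner dimensions are at most $N$. A vector is the case of one column. An MPS of bond dimension $D$ is a unit vector of TT rank at most $D$.
\end{defn}

Every vector in the range of such a $U$ has TT rank at most $N$. Ranks add under sums and under concatenation of columns. Inner products of TTs can be computed in polynomial time, also after contracting any set of qubits with a product vector. For a parameter $R$ we use the weak norm
\[
\|F\|_{(R)}=\sup\{\|w^*F\| : \|w\|=1,\ w\text{ has TT rank at most }R\}\le\|F\|_{\op}.
\]

\begin{defn}
An \emph{adaptive basis} is a decision tree that measures all $m$ qubits. Each node selects an unmeasured qubit and an orthonormal basis of $\bC^2$. We identify each leaf with the corresponding product vector $y$; these vectors form an orthonormal basis. The tree has \emph{order} $\pi$ if every path visits the qubits in the order $\pi$.

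An \emph{elementary sketch} is an operator $M=\sum_y f(y)\,yy^*$ with $f(y)\in\{-1,0,1\}$. A \emph{sketch of weight $\Gamma$} is a sum $O=\sum_i c_iM_i$ of elementary sketches with $c_i\ge0$ and $\sum_ic_i\le\Gamma$.
\end{defn}

A sketch of weight $\Gamma$ is Hermitian, and $\|O\|_{\op}\le\Gamma$. Given one copy of a state $\rho$, draw $i$ with probability proportional to $c_i$, run the tree of $M_i$, and multiply the value $f(y)$ by $\sum_jc_j$. The result is an unbiased estimate of $\tr(O\rho)$ that lies in $[-\Gamma,\Gamma]$.

\section{Main idea of the algorithm}\label{sec:idea}

For an interval $J$ of qubits, let $\rho_J$ be the marginal of $\psi$ and let $W_J$ be its range. The space $W_J$ lies in the span of the at most $D^2$ entries of the matrix product $\prod_{j\in J}C_j(x_j)$. Hence $\dim W_J\le D^2$, and every vector in $W_J$ has TT rank at most $D^2$. If $J$ is a prefix, both bounds improve to $D$.

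If $J$ is the union of adjacent intervals $J_1$ and $J_2$, then $W_J\subseteq W_{J_1}\otimes W_{J_2}$. Orthonormal bases of these spaces are therefore related by
\[
U_J=UG_J,\qquad U=U_{J_1}\otimes U_{J_2}.
\]
The small core $G_J$ is a basis for the range of the small matrix $B=U^*\rho_JU$. It thus suffices to estimate $\tr(HB)$ for Hermitian $H$. A sketch $O$ with $U^*OU=H$ would do this if $U$ were exact.

In fact $U$ is an earlier estimate. We measure its error by the \emph{leak}
\[
\ell(U)=1-\tr(U^*\rho_JU).
\]
The equation $U^*OU=H$ permits a bias of order $\Gamma\sqrt{\ell(U)}$, and the next leak can be as large as this bias. Taking a square root at each of $\log_2n$ levels would force exponentially small initial errors. We therefore ask for the stronger equation
\begin{equation}\label{eq:interp}
OU\approx UH ,
\end{equation}
which removes the first-order bias. Because $\psi$ has low TT rank, \eqref{eq:interp} is needed only in the weak norm.

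\begin{prop}\label{prop:bias}
Let $U$ be an isometry on $J$, and suppose that every vector in $\ran U+W_J$ has TT rank at most $R$. If $O$ is a sketch of weight $\Gamma$ and $\|OU-UH\|_{(R)}\le\eta$, then
\[
|\tr(O\rho_J)-\tr(HU^*\rho_JU)|\le3\eta+\Gamma\ell(U).
\]
\end{prop}

\begin{proof}
Write $\rho_J=\Psi\Psi^*$, and put $C=U^*\Psi$, $E=\Psi-UC$ and $F=OU-UH$. Then $U^*E=0$, $\|C\|\le1$ and $\|E\|^2=\ell(U)\le1$. Expanding $\Psi=UC+E$ gives
\[
\tr(O\rho_J)=\tr(HCC^*)+\tr\big((UC)^*FC\big)+2\re\tr(E^*FC)+\tr(E^*OE).
\]
Let $\Pi$ be the orthogonal projector onto $\ran U+W_J$. It fixes $UC$ and $E$, and $\|\Pi F\|_{\op}\le\eta$. The last three terms are therefore at most $\eta$, $2\eta$ and $\Gamma\ell(U)$ in absolute value.
\end{proof}

It remains to solve \eqref{eq:interp} with small weight. We use matching pursuit \cite{MZ}. The residual $Z=UH-OU$ has few columns, so each step only needs an elementary sketch that correlates with the \emph{low-rank} operator $ZU^*+UZ^*$.

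\section{Description of the main algorithm: TT-AS}\label{sec:alg}

Algorithm~\ref{alg:main} works on a binary tree of intervals. The leaves are single qubits, the root is the whole chain, and each internal node is the union of its two children. As in \cite{HHLSK}, a sketching step produces a small matrix from the data, and a trimming step cuts it to the target rank. Here the sketches are themselves computed from the cores found so far.

\begin{algorithm}[ht]
\caption{TT-AS.}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE Copies of $\psi$; a tree of intervals; target ranks $K_J$, equal to $1$ at the root; parameters $R$ and $\eta$.
\STATE Set $U_J=I_2$ at every leaf.
\FOR{each internal node $J=J_1\cup J_2$, children first}
\STATE Let $U=U_{J_1}\otimes U_{J_2}$, and let $d$ be its number of columns.
\STATE Fix a Frobenius-orthonormal basis $H_1,\dots,H_{d^2}$ of the Hermitian $d\times d$ matrices.
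\STATE $O_a\leftarrow\textsc{SketchForming}(U,H_a,R,\eta)$ for each $a$.
\STATE \textsc{Sketching}: from fresh copies, find real $b_a$ with $|b_a-\tr(O_a\rho_J)|\le\eta$. Set $\hat B=\sum_ab_aH_a$.
\STATE \textsc{Trimming}: let $G_J$ consist of orthonormal eigenvectors for the $\min(K_J,d)$ largest eigenvalues of $\hat B$. Set $U_J=UG_J$.
\ENDFOR
\RETURN the unit vector $U_J$ at the root.
\end{algorithmic}
\end{algorithm}

\subsection{Details of the subroutines}
For $m\ge2$ qubits and a rank bound $r$, put
\begin{equation}\label{eq:param}
k=768r^7,\qquad L=\lceil2k\ln m\rceil,\qquad \gamma(m,r)=k^{-(k+1)(L+1)}=m^{-O(r^{15})}.
\end{equation}
Call an order of the qubits \emph{admissible} if it arises as follows. While at least $k$ qubits remain, split them into $k$ consecutive blocks whose sizes differ by at most one, longer blocks first. Choose one block, list its qubits from left to right, and delete it. At the end, list the remaining qubits from left to right.

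Each round deletes at least a fraction $1/(2k)$ of the remaining qubits. So there are at most $L$ rounds and at most $k^L$ admissible orders. Each round adds one interval of the original chain to the deleted set. Consequently,
\begin{equation}\label{eq:intervals}
\text{every initial segment of an admissible order is a union of at most $L+1$ intervals.}
\end{equation}

Section~\ref{sec:exist} constructs an elementary sketch $M_\pi(T)$ for each admissible $\pi$ and each Hermitian $T$ of rank at most $r$. Applying such a sketch to a TT can produce a vector of very high rank. The following subroutine, analyzed in Appendix~\ref{app:compress}, restores low rank while barely increasing the norm.

\begin{lemma}[\textsc{Compressing}]\label{lem:compress}
Let $z,u$ be given TT vectors with $\|z\|\le1=\|u\|$. Let $M$ be an elementary sketch of admissible order, let $c\in[0,1]$, and put $v=z-cMu$. For $\zeta,\beta\in(0,1)$, a classical randomized algorithm returns a TT vector $z'$ of rank $\poly(m,R,1/\zeta)$ such that, with probability at least $1-\beta$,
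\[
\|z'\|\le\|v\|+2\zeta,\qquad\|z'-v\|_{(R)}\le2\zeta .
\]
Its time is polynomial in $m$, $R^L$, $1/\zeta$, $\log(1/\beta)$, the ranks of $z$ and $u$, and the time needed to follow and evaluate one path of $M$.
\end{lemma}

\begin{algorithm}[ht]
\caption{\textsc{SketchForming}.}\label{alg:form}
\begin{algorithmic}[1]
\REQUIRE An isometry $U$ on $m\ge2$ qubits with $d$ columns, given as a TT of rank at most $R$; a Hermitian $H$ with $\|H\|=1$; $\eta\in(0,1)$.
\STATE Set $r=2d$, $\gamma=\gamma(m,r)$, $t_*=\lceil16d\gamma^{-2}\ln(2/\eta)\rceil$ and $\zeta=\eta/(8t_*\sqrt d)$.
\STATE Set $O=0$ and $Z=UH$.
\WHILE{$\|Z\|>\eta/2$ and fewer than $t_*$ iterations have been made}
\STATE Set $T=(ZU^*+UZ^*)/2$ and $c=\gamma\|Z\|/(2d)$.
\FOR{each admissible order $\pi$}
\STATE Apply \textsc{Compressing} to each column of $Z-cM_\pi(T)U$, obtaining $Z'_\pi$.
\STATE Set $Z_\pi=Z'_\pi-US_\pi$, where $S_\pi$ is the skew-Hermitian part of $U^*Z'_\pi$.
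\ENDFOR
\STATE For a $\pi$ that minimizes $\|Z_\pi\|$, set $O\leftarrow O+cM_\pi(T)$ and $Z\leftarrow Z_\pi$.
\ENDWHILE
\RETURN $O$, stored as the list of triples $(c,\pi,T)$.
\end{algorithmic}
\end{algorithm}

\subsection{Complexity}
Let $d$ bound the number of columns of every $U$ in Algorithm~\ref{alg:main}, and evaluate \eqref{eq:param} at $m=n$, $r=2d$. The output rank in Lemma~\ref{lem:compress} does not depend on the input ranks. So the rank of $Z$ stays at most $\poly(n,d,R,1/\zeta)$ throughout. By Theorem~\ref{thm:detect} below, a path of $M_\pi(T)$ costs a polynomial in this rank, $n$ and $2^k$. Both $2^k$ and the number of admissible orders are at most $1/\gamma$.

By Proposition~\ref{prop:form} below, every sketch has weight $8/\gamma$. Hoeffding's inequality then bounds the number of copies needed in \textsc{Sketching}. We divide a failure probability $\beta$ equally among all randomized steps. The total time, and hence the number of copies, is
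\begin{equation}\label{eq:cost}
\poly\big(n,\ d,\ 1/\gamma,\ R^L,\ 1/\eta,\ \log(1/\beta)\big).
\end{equation}

\section{Existence and construction of sketches for TT-AS}\label{sec:exist}

\subsection{Detecting a low-rank operator}
The existence part of the next theorem uses no tensor train structure. It is important that $\gamma$ does not depend on the TT rank, because the residuals in Algorithm~\ref{alg:form} can have TT rank far larger than $1/\gamma$.

\begin{theorem}\label{thm:detect}
Let $T$ be a Hermitian operator of rank at most $r$ on $m\ge2$ qubits. There are elementary sketches $M_\pi(T)$, one of each admissible order $\pi$, such that
\[
\max_\pi\ \tr\big(M_\pi(T)\,T\big)\ge\gamma(m,r)\,\|T\|_1 .
\]
Suppose $T$ is given as $VSV^*$, where $V$ is a TT of rank $N$ with $r$ columns. Then the bases along any path of $M_\pi(T)$, and the value at its leaf, can be computed deterministically in time $\poly(m,N,2^k)$.
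\end{theorem}

We need two lemmas. The first is the qubit case of the argument in \cite{Wal}.

\begin{lemma}\label{lem:walgate}
For any two density matrices $\tau,\tau'$ on a block of qubits, there is a left-to-right adaptive basis such that $y^*\tau y=y^*\tau'y$ at every leaf.
\end{lemma}

\begin{proof}
The marginal of $\tau-\tau'$ on the first qubit is a traceless Hermitian $2\times2$ matrix. Let $e_1,e_2$ be orthonormal eigenvectors of it, and measure in the basis $(e_1\pm e_2)/\sqrt2$. For either outcome $y_1$, the operator $(y_1^*\otimes I)(\tau-\tau')(y_1\otimes I)$ is again Hermitian and traceless. Repeat the construction on this operator. After the last qubit it is the scalar zero.
\end{proof}

The second lemma measures one block while keeping a fraction of the trace norm that is independent of $m$. For a vector $y$ on a block, write $A_y=(y^*\otimes I)A$ and $T_y=(y^*\otimes I)T(y\otimes I)$. The operator $T_y$ is again Hermitian of rank at most $r$.

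\begin{lemma}\label{lem:round}
Let $T$ be Hermitian of rank at most $r$, and let the qubits be divided into $k=768r^7$ blocks. Then some block has a left-to-right adaptive basis such that
\[
\sum_y\|T_y\|_1\ge k^{-k}\|T\|_1 .
\]
\end{lemma}

\begin{proof}
Normalize so that $\|T\|_1=1$. The spectral decomposition gives $T=A_0B_0^*$, where $A_0,B_0$ have $r$ columns and $A_0^*A_0=B_0^*B_0$ is the diagonal matrix of absolute eigenvalues.

We modify a pair $(A,B)$ with $\|A\|=\|B\|=1$, starting from $(A_0,B_0)$. The modifications serve only to choose a basis, and are never performed on a quantum state. Put $\rho=A^*A$ and $\sigma=B^*B$, which are $r\times r$ density matrices, and define
\[
\Phi=\tr(\rho\sigma)+\frac{\tr\rho^2+\tr\sigma^2}{4r}\in[0,3/2].
\]
Initially $\Phi\ge1/r$.

Let $\delta=1/(8r^3)$, and fix an orthonormal basis $\mathcal H$ of the Hermitian $r\times r$ matrices. Given a block and $H\in\mathcal H$, let $C_H$ be the marginal on that block of
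\[
A\big(H-\tr(H\rho)I\big)A^* .
\]
Call the block \emph{quiet for $A$} if $\|C_H\|_1\le\delta$ for all $H\in\mathcal H$, and define quietness for $B$ in the same way. For a projector $P$ on the block, put $p=\|PA\|^2$ and $\rho_P=A^*PA/p$, omitting outcomes with $p=0$. Then
\begin{equation}\label{eq:shift}
\tr(PC_H)=p\,\tr\big(H(\rho_P-\rho)\big).
\end{equation}

\emph{Finding a quiet block.} Examine the blocks in turn, and stop at the first one that is quiet for both current matrices. Suppose the present block is not quiet for $A$; the case of $B$ is symmetric. Choose $H$ with $\|C_H\|_1>\delta$. Let $P_+$ project onto the positive eigenspace of $C_H$, and let $P_-=I-P_+$. Then $\sum_\pm p_\pm\rho_\pm=\rho$, and \eqref{eq:shift} gives $\sum_\pm p_\pm\|\rho_\pm-\rho\|>\delta$.

Let $\Phi_\pm$ be the potential after $A$ is replaced by $P_\pm A/\sqrt{p_\pm}$. The term $\tr(\rho\sigma)$ is linear in $\rho$, so
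\[
\sum_\pm p_\pm(\Phi_\pm-\Phi)=\frac1{4r}\sum_\pm p_\pm\|\rho_\pm-\rho\|^2\ge\frac{\delta^2}{4r}=\frac3k .
\]
For one of the two signs, $p_\pm(\Phi_\pm-\Phi)\ge3/(2k)$. For that sign, $\Phi_\pm-\Phi\ge3/(2k)$ and $p_\pm\ge1/k$. Make this replacement and go to the next block.

Since $\Phi$ starts above zero and never exceeds $3/2$, fewer than $k$ replacements occur. We therefore stop at some block. At that point $\Phi\ge1/r$, and so $\tr(\rho\sigma)\ge1/(2r)$. Moreover,
\begin{equation}\label{eq:virtual}
XTY=\kappa AB^*,\qquad\kappa\ge k^{-k/2},
\end{equation}
where $X$ and $Y$ are orthogonal projectors that act only on earlier blocks.

\emph{Measuring the quiet block.} Apply Lemma~\ref{lem:walgate} to the marginals of $AA^*$ and $BB^*$ on this block. The resulting basis has $\|A_y\|^2=\|B_y\|^2=:p_y$ for all $y$. Put $\rho_y=A_y^*A_y/p_y$ and $\sigma_y=B_y^*B_y/p_y$. By \eqref{eq:shift} and quietness,
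\[
\sum_yp_y\|\rho_y-\rho\|\le\sum_{H\in\mathcal H}\sum_y|y^*C_Hy|\le r^2\delta .
\]
The same bound holds for $\sigma_y$. Since $0\le\tr(\rho_y\sigma_y)\le1$, we have
\[
\|A_yB_y^*\|_1\ge\|A_yB_y^*\|=p_y\sqrt{\tr(\rho_y\sigma_y)}\ge p_y\tr(\rho_y\sigma_y).
\]
Density matrices have Frobenius norm at most one, so $\tr(\rho_y\sigma_y)\ge\tr(\rho\sigma)-\|\rho_y-\rho\|-\|\sigma_y-\sigma\|$. Therefore
\[
\sum_y\|A_yB_y^*\|_1\ge\frac1{2r}-2r^2\delta=\frac1{4r}.
\]
The projectors $X$ and $Y$ do not act on the measured block. Hence \eqref{eq:virtual} gives $\|T_y\|_1\ge\|XT_yY\|_1=\kappa\|A_yB_y^*\|_1$. Summing over $y$ and using $k^{-k/2}/(4r)\ge k^{-k}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
While at least $k$ qubits remain, form the blocks used in the definition of admissible orders and apply Lemma~\ref{lem:round}. On outcome $y$, continue with $T_y$. If $T_y=0$, continue in any admissible way.

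Eventually an operator $T'$ on $m'<k$ qubits remains. The $4^{m'}$ Pauli strings $P$ satisfy $\sum_P|\tr(PT')|^2=2^{m'}\|T'\|^2$. So one of them has
\[
|\tr(PT')|\ge2^{-m'/2}r^{-1/2}\|T'\|_1\ge k^{-k}\|T'\|_1 .
\]
Measure the remaining qubits in eigenbases of its factors. Altogether we have built an adaptive basis with
\[
\sum_y|y^*Ty|\ge k^{-k(L+1)}\|T\|_1 ,
\]
and each of its paths follows an admissible order.

Let $M_\pi(T)$ follow this tree for as long as the next qubit agrees with $\pi$. If it reaches a leaf $y$, its value is the sign of $y^*Ty$. Otherwise it completes the order $\pi$ in the standard basis and has value zero. Then $\sum_\pi\tr(M_\pi(T)T)=\sum_y|y^*Ty|$. There are at most $k^L$ orders, which proves the inequality.

It remains to bound the time. We have $T_y=V_ySV_y^*$, and $V_y$ is a TT of rank at most $N$ on the remaining qubits. The factors $A_0,B_0$ are obtained from $V$ by right multiplication with $r\times r$ matrices computed from $V^*V$ and $S$.

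On each block, the entries of the product of the cores span a space of dimension at most $N^2$. Their Gram matrix gives orthonormal coordinates for this space. Each $C_H$ is supported on it, and each $P_\pm$ preserves it. The search for a quiet block is thus linear algebra on a TT with $k$ sites of dimension at most $N^2$, and it increases no bond dimension between blocks. The quiet block has not been modified, so the $2\times2$ matrices in Lemma~\ref{lem:walgate} are ordinary TT contractions. The final Pauli string is found by enumeration. All ties are broken by a fixed rule.
\end{proof}

\subsection{Correctness of \textsc{SketchForming}}

\begin{prop}\label{prop:form}
If all its calls to \textsc{Compressing} succeed, Algorithm~\ref{alg:form} returns a sketch $O$ of weight $8/\gamma(m,2d)$ such that $\|OU-UH\|_{(R)}\le\eta$.
\end{prop}

\begin{proof}
At the start of every iteration, $U^*Z$ is Hermitian. Hence $T$ has rank at most $2d$ and
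\[
\|T\|^2=\tfrac12\big(\|Z\|^2+\|U^*Z\|^2\big),\qquad\text{so}\qquad\|T\|_1\ge\|Z\|/2 .
\]
By Theorem~\ref{thm:detect}, some $M=M_\pi(T)$ satisfies $\re\tr(Z^*MU)=\tr(MT)\ge\gamma\|Z\|/2$. Since $\|MU\|^2\le d$, the choice of $c$ gives
\[
\|Z-cMU\|^2\le\Big(1-\frac{\gamma^2}{4d}\Big)\|Z\|^2 .
\]
Compression increases the norm by at most $2\zeta\sqrt d=\eta/(4t_*)$. This is at most $\gamma^2\|Z\|/(16d)$, because $\|Z\|>\eta/2$ and $t_*\ge8d/\gamma^2$. Subtracting $US_\pi$ is a real-orthogonal projection and cannot increase the norm.

Each iteration therefore multiplies $\|Z\|$ by at most $1-\gamma^2/(16d)$. Initially $\|Z\|=1$, so the hypotheses of Lemma~\ref{lem:compress} hold throughout, and the loop ends with $\|Z\|\le\eta/2$. The coefficients $c$ sum to at most
\[
\frac{\gamma}{2d}\cdot\frac{16d}{\gamma^2}=\frac8\gamma .
\]

Now fix any $\pi$ and put $E=Z'_\pi-(Z-cM_\pi(T)U)$. Lemma~\ref{lem:compress} gives $\|E\|_{(R)}\le2\zeta\sqrt d$. Vectors in the range of $U$ have TT rank at most $R$, so $\|U^*E\|_{\op}\le2\zeta\sqrt d$. The matrix $U^*(Z-cM_\pi(T)U)$ is Hermitian, so $S_\pi$ is the skew-Hermitian part of $U^*E$. Thus $\|US_\pi\|_{\op}\le2\zeta\sqrt d$.

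It follows that one iteration changes $UH-OU-Z$ by at most $4\zeta\sqrt d$ in the weak norm. This matrix starts at zero. At the end,
\[
\|UH-OU\|_{(R)}\le4\zeta\sqrt d\,t_*+\|Z\|\le\eta .\qedhere
\]
\end{proof}

\section{Application of TT-AS to matrix product states}\label{sec:mps}

\begin{theorem}\label{thm:main}
Let $n,D\ge2$ and $\eps,\beta\in(0,1)$, and let $\psi$ be an $n$-qubit MPS of bond dimension $D$. Adaptive single-qubit measurements and classical computation produce, with probability at least $1-\beta$, an MPS of bond dimension $D$ and infidelity at most $\eps$. The time and the number of copies are bounded as follows.
\begin{itemize}
\item[(a)] For arbitrary $\psi$, they are at most $n^{O(D^{60}\log n)}\poly(1/\eps,\log(1/\beta))$.
\item[(b)] Suppose we are given $\mu>0$ such that all nonzero eigenvalues of all prefix marginals $\rho_{\{1,\dots,t\}}$ are at least $\mu$. Then they are at most $n^{O(D^{15})}\poly(1/\eps,1/\mu,\log(1/\beta))$.
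\end{itemize}
\end{theorem}

We first bound the growth of the leak at one node, and then choose the tree. Throughout, we condition on the success of all randomized steps.

\subsection{Stable estimation of one core}

\begin{lemma}\label{lem:node}
At a node $J$, suppose that $\dim W_J\le K_J$, that $R$ satisfies the hypothesis of Proposition~\ref{prop:bias}, and that the sketches have weight $\Gamma$. Put
\[
\ell=\ell(U_{J_1})+\ell(U_{J_2}),\qquad\xi=d\,(4\eta+\Gamma\ell).
\]
\begin{itemize}
\item[(i)] We have $\ell(U_J)\le\ell+2K_J\xi$.
\item[(ii)] If the nonzero eigenvalues of $\rho_J$ are at least $\mu\ge2\ell$, then $\ell(U_J)\le\ell+8K_J\xi^2/\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Orthogonal projectors satisfy $I-P_1\otimes P_2\preceq(I-P_1)\otimes I+I\otimes(I-P_2)$, so $\ell(U)\le\ell$. Let $B=U^*\rho_JU$. Propositions~\ref{prop:bias} and~\ref{prop:form} give $|b_a-\tr(H_aB)|\le4\eta+\Gamma\ell$ for all $a$. Hence $\|\hat B-B\|\le\xi$.

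Put $Q=I-G_JG_J^*$, so that $\ell(U_J)=\ell(U)+\tr(QB)$. The matrix $B$ is positive semidefinite of rank at most $K_J$. By Weyl's inequality, the discarded eigenvalues of $\hat B$ lie in $[-\xi,\xi]$. Therefore $\|QB\|_{\op}\le2\xi$. Since $QB$ has rank at most $K_J$, this proves (i).

For (ii), write $\Psi=UC+E$ as in Proposition~\ref{prop:bias}. The matrix $C^*C=\Psi^*\Psi-E^*E$ vanishes on $\ker\Psi$, and it is at least $\mu-\ell\ge\mu/2$ on the orthogonal complement. So the nonzero eigenvalues of $B=CC^*$ are at least $\mu/2$, and $B\preceq2B^2/\mu$. Thus
\[
\tr(QB)\le\frac2\mu\|QB\|^2\le\frac{8K_J\xi^2}{\mu}.\qedhere
\]
\end{proof}

\subsection{Arbitrary matrix product states}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Use a balanced tree of height $h=\lceil\log_2n\rceil$, with $K_J=D^2$ below the root. Then $d\le D^4$, and all sketches have weight
\[
\Gamma=8/\gamma(n,2D^4)=n^{O(D^{60})}.
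\]
If $U_1,U_2$ have TT ranks $R_1,R_2$ and $U_1$ has $K$ columns, then $U_1\otimes U_2$ has TT rank at most $\max(R_1,KR_2)$. Every isometry in the algorithm therefore has TT rank at most $2D^{2h}$, and we may take $R=2D^{2h}+D^2$.

Let $\ell_j$ be the largest leak at a node of height at most $j$. Then $\ell_0=0$, and Lemma~\ref{lem:node}(i) gives
\[
\ell_j\le6D^6\Gamma\,\ell_{j-1}+8D^6\eta .
\]
By induction, $\ell_j\le(14D^6\Gamma)^j\eta$. Choose $\eta=\eps\,(14D^6\Gamma)^{-h}/(4n)$. The leak at the root is the infidelity of the output $\phi$, and it is at most $\eps/(4n)$. After adjusting the global phase of $\psi$, we have $\|\phi-\psi\|^2\le\eps/(2n)$.

Finally we round $\phi$ to rank $D$. TT rounding \cite{Ose} runs in polynomial time, and its error is at most $\sqrt{n-1}$ times that of the best approximation of TT rank $D$. Its output $\phi'$ thus satisfies
\[
\|\phi'-\psi\|^2\le(1+\sqrt{n-1})^2\,\frac{\eps}{2n}\le\eps .
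\]
The infidelity of $\phi'/\|\phi'\|$ is the squared distance from $\psi$ to the line through $\phi'$, so it is at most $\eps$.

For the cost, $L=O(D^{28}\log n)$ and $\log R=O(\log D\log n)$. Hence $R^L$ and $\eps/\eta$ are both $n^{O(D^{60}\log n)}$, and \eqref{eq:cost} gives the claim.
\end{proof}

\subsection{Polynomial time when Schmidt coefficients are not small}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Use the tree that merges $\{1,\dots,t-1\}$ with $\{t\}$ for $t=2,\dots,n$, with $K_J=D$ below the root. Now $d\le2D$ and every isometry has TT rank at most $2D$. We may take
\[
R=3D,\qquad\Gamma=8/\gamma(n,4D)=n^{O(D^{15})},\qquad\eta=\frac{\eps\mu}{800D^3n\Gamma}.
\]
Let $\ell_t$ be the leak at $\{1,\dots,t\}$. We claim that $\ell_t\le t\eta/(n\Gamma)$, which is clear for $t=1$. If the claim holds for $t-1$, then $\ell_{t-1}\le\mu/2$ and $\xi\le10D\eta$. Lemma~\ref{lem:node}(ii) then gives
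\[
\ell_t-\ell_{t-1}\le\frac{800D^3\eta^2}{\mu}\le\frac{\eta}{n\Gamma}.
\]
This proves the claim, and so $\ell_n\le\eps$. The cores $G_J$ already form an MPS of bond dimension $D$. Since $R^L=n^{O(D^7\log D)}$, the cost follows from \eqref{eq:cost}.
\end{proof}

\section{Necessity of feed-forward}\label{sec:lower}

A protocol has \emph{no feed-forward} if it chooses all $n$ single-qubit bases for a copy before measuring that copy. The choice may be random and may depend on outcomes from earlier copies. For general states, an exponential lower bound for nonadaptive certification appears in \cite{GHO}. We show that the obstruction is already present at constant bond dimension.

\begin{theorem}\label{thm:lower}
Let $n=4b+1$. There are two MPS of bond dimension $4$, both satisfying the hypothesis of Theorem~\ref{thm:main}(b) with $\mu=1/12$, with the following property. Any protocol without feed-forward that learns each of them to infidelity $1/3$ with probability $2/3$ uses at least $\frac13(64/63)^{b/2}$ copies.
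\end{theorem}

\begin{proof}
Let $\chi_0=|0000\rangle$, and let $\chi_2$ be the normalized sum of the six four-bit strings of weight two. Put
\[
\psi_\pm=\frac{|0\rangle\otimes\chi_0^{\otimes b}\pm|1\rangle\otimes\chi_2^{\otimes b}}{\sqrt2}.
\]
The two terms have TT ranks $1$ and $3$. The marginal on a proper suffix is the average of the marginals of the two terms. These two marginals commute, and their nonzero eigenvalues are at least $1/6$. A prefix has the same nonzero eigenvalues as the complementary suffix, so we may take $\mu=1/12$.

Measure four qubits along unit Bloch vectors $(u_i,z_i)\in\mathbb R^2\times\mathbb R$, with outcomes $s_i=\pm1$. For $i\ne j$,
\[
\begin{array}{lll}
\text{under }\chi_0:&\mathbb Es_i=z_i,&\mathbb Es_is_j=z_iz_j,\\[2pt]
\text{under }\chi_2:&\mathbb Es_i=0,&\mathbb Es_is_j=\tfrac23\,u_i\cdot u_j-\tfrac13z_iz_j .
\end{array}
\]
Suppose the two outcome distributions $p,q$ had total variation distance at most $1/8$. Then these expectations would differ by at most $1/4$. This gives $|z_i|\le1/4$ and $|u_i\cdot u_j|\le1/2$. But among four lines in a plane, two meet at an angle of at most $\pi/4$. For that pair, $|u_i\cdot u_j|\ge15/(16\sqrt2)>1/2$, a contradiction.

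The distance therefore exceeds $1/8$, and Cauchy--Schwarz gives $\sum_s\sqrt{p(s)q(s)}\le\sqrt{63/64}$. In any product basis, the total variation distance between the outcomes for $\psi_+$ and $\psi_-$ is at most
\[
\sum_y\big|y^*(|0\rangle\otimes\chi_0^{\otimes b})\big|\,\big|y^*(|1\rangle\otimes\chi_2^{\otimes b})\big|\le(63/64)^{b/2},
\]
because the sum factorizes over the blocks. By coupling one copy at a time, the transcripts on $N$ copies are within distance $N(63/64)^{b/2}$. The states $\psi_\pm$ are orthogonal, so no output has infidelity at most $1/3$ with both. A successful learner therefore needs this distance to be at least $1/3$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Matrix product states of constant or polylogarithmic bond dimension can be learned in quasi-polynomial time without entangling gates. Single-qubit measurements suffice when classical feed-forward is available, and they require exponentially many copies when it is not.

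Two questions remain. The first is whether the factor $\log n$ in the exponent of Theorem~\ref{thm:main}(a) can be removed. It arises mainly because small eigenvalues allow the leak to grow by a factor $\Gamma$ at every level. The second is whether the time can be made polynomial in $n$ and $D$ jointly. Our analysis also assumes exact arithmetic and noiseless measurements, and it allows classical computation between measurements on one copy.

\appendix
\section{Validity of \textsc{Compressing}}\label{app:compress}

The subroutine is a recursive sketch-and-trim sweep on classically generated samples. Its truncation estimate is the one behind improper agnostic learning of MPS \cite{Bak}, and the weak norm is the comparator-dual norm of \cite{CC}. The importance sampling of inner products follows \cite{VdN}. The point to verify here is that the sweep can be run in an adaptive basis.

\begin{lemma}\label{lem:sweep}
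Fix an adaptive basis of order $\pi$ and a vector $v$. Suppose we can evaluate $y^*v$ at any leaf. Suppose also that $|y^*v|^2\le9q(y)$ for a distribution $q$ on the leaves, and that we can compute the $q$-probability of every node of the tree.

Then, with $\poly(m,R,1/\zeta,\log(1/\beta))$ operations and evaluations, we can compute a TT $\tilde v$ in the order $\pi$, of rank $O(m^2R/\zeta^2)$, such that the following holds with probability at least $1-\beta$. We have $\|\tilde v\|\le\|v\|+\zeta$. Moreover, $|w^*(v-\tilde v)|\le\zeta$ for every unit vector $w$ whose unfoldings at the initial segments of $\pi$ have rank at most $R$.
\end{lemma}

\begin{proof}
Number the qubits in the order $\pi$, and put $N=\lceil44m^2R/\zeta^2\rceil$. Let $\tau_s$ be the marginal of $vv^*$ on qubits $s,\dots,m$. Its trace is at most $9$.

Start from $V_{m+1}=1$. For $s=m,\dots,2$, put $V=I_2\otimes V_{s+1}$, and compute a Hermitian estimate of $V^*\tau_sV$ with spectral error at most $1/N$. Let $V_s$ be $V$ times the top $N$ eigenvectors of this estimate, or all of them if there are fewer. Finally put $V_1=I_2\otimes V_2$, compute a vector $a$ with $\|a-V_1^*v\|\le\zeta/2$, and return $\tilde v=V_1a$. The bound on $\|\tilde v\|$ is immediate.

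Let $Q_s=I_2\otimes V_{s+1}V_{s+1}^*-V_sV_s^*$ be the projector discarded at step $s$. The $(N+1)$-st eigenvalue of $V^*\tau_sV$ is at most $9/N$. Hence $\|Q_s\tau_sQ_s\|_{\op}\le11/N$.

Unfold vectors between qubits $s-1$ and $s$. The unfolding of $(I\otimes Q_s)v$ has spectral norm at most $\sqrt{11/N}$, and that of $w$ has trace norm at most $\sqrt R$. Since $I-V_1V_1^*=\sum_{s=2}^mI\otimes Q_s$, we obtain
\[
|w^*(v-\tilde v)|\le m\sqrt{11R/N}+\zeta/2\le\zeta .
\]

It remains to produce the estimates. Write a leaf as $x\otimes y$, where $x$ is the outcome on the first $s-1$ qubits. The vectors $x$ form an orthonormal basis, and for each $x$ so do its continuations $y$. With $v_x=(x^*\otimes I)v$, we have $\tau_s=\sum_xv_xv_x^*$.

For a column $e$ of $V$, define
\[
Y_e(x,y)=\frac{(e^*y)\,\big((x\otimes y)^*v\big)}{\sqrt{q(x)}\;q(y\mid x)} .
\]
This quantity is computable, because $e$ is a TT and $y$ is a product vector. Under $q$,
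\[
\mathbb E[Y_e\mid x]=\frac{e^*v_x}{\sqrt{q(x)}},\qquad\mathbb E\big[|Y_e|^2\mid x\big]\le9\sum_y|e^*y|^2=9 .
\]
Draw $x$, and then draw two conditionally independent continuations $y,y'$. The product $Y_e(x,y)\overline{Y_{e'}(x,y')}$ has mean $e^*\tau_se'$ and second moment at most $81$. For $s=1$, the variable $Y_e$ itself has mean $e^*v$ and second moment at most $9$. Each step has at most $4N^2$ entries to estimate. Medians of means therefore give the required accuracies with polynomially many samples.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Let $M$ have order $\pi$. In its basis, $y^*v=y^*z-cf(y)\,y^*u$ is computable. Put
\[
q(y)=\frac{|y^*z|^2+|y^*u|^2}{\|z\|^2+1}.
\]
Then $|y^*v|^2\le4q(y)$, and the probability of each node is a TT contraction. By \eqref{eq:intervals}, an initial segment of $\pi$ is separated from its complement by at most $2L+2$ bonds of the original chain. So a vector of TT rank $R$ has rank at most $R^{2L+2}$ at each of these unfoldings. Apply Lemma~\ref{lem:sweep} with this rank bound and failure probability $\beta/2$. We obtain a TT $\tilde v$ in the order $\pi$ with
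\[
\|\tilde v\|\le\|v\|+\zeta\le3,\qquad\|\tilde v-v\|_{(R)}\le\zeta .
\]

If $\tilde v=0$, return zero. Otherwise apply Lemma~\ref{lem:sweep} again, now to $\tilde v$, with the standard basis in the original order, rank bound $R$, and failure probability $\beta/2$. Use $q(y)=|y^*\tilde v|^2/\|\tilde v\|^2$, whose marginals on any set of qubits are contractions of $\tilde v$. The output $z'$ is a TT in the original order, of rank $O(m^2R/\zeta^2)$. Adding the errors of the two sweeps gives both inequalities.
\end{proof}

\end{document}
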